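\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Kn}{\mathrm{K3}^{[n]}}
\newcommand{\Per}{\mathcal{P}_0^+}
\newcommand{\spn}[1]{\langle #1\rangle}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
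\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title{K\"ahler Monodromy and Derived Categories of Hilbert Schemes of Points on K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For projective hyperk\"ahler manifolds of $\Kn$ type, the monodromy action on the derived category predicted by mirror symmetry is constructed. The group which acts is the orbifold fundamental group of the complement of an explicit hyperplane arrangement in the period domain of the extended Mukai lattice. The action is obtained for every such manifold of Picard number at least 8, for the Hilbert schemes of points on every projective K3 surface of Picard number at least 4, and for the general member of every complete lattice polarized family. Two other results are included. The derived equivalences across walls of the ample cone are shown to satisfy the braid relations, and Markman's hyperholomorphic Fourier--Mukai kernels are shown to be unique, to be stable away from an explicit set of walls, and to satisfy a cocycle relation.
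\end{abstract}

\tableofcontents

\section{Introduction}

This paper constructs an action of a fundamental group on the derived category of the Hilbert scheme of points on a K3 surface, and on those of its projective deformations. Following Kontsevich (see \cite{Hor}), mirror symmetry predicts that the derived category of a Calabi--Yau manifold is one fiber of a local system of categories over its stringy K\"ahler moduli space. For a K3 surface the local system comes from Bridgeland's theorem that a component of the space of stability conditions covers the complement of a hyperplane arrangement in a period domain \cite{Bri}. No such covering theorem is available for compact hyperk\"ahler manifolds of higher dimension.

The local version of the problem concerns Hilbert schemes of points on ADE surfaces, which are quiver varieties. Their K-theory carries an action of a quantum loop algebra, and the wall-crossing operators of the associated quantum Weyl group are indexed by a periodic hyperplane arrangement \cite{OS}. Bezrukavnikov and Okounkov predict that the fundamental group of the complexified complement acts on the derived category (see \cite{Oko}). Such actions were built from window categories by Halpern-Leistner and Sam \cite{HLS}.

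DeHority \cite{DeH} passed from ADE surfaces to K3 surfaces at the level of cohomology, by gluing local Lie algebra actions along the isomorphisms induced by flops, and asked for a quantum version. A K3 surface has no torus action to supply the quantum parameter, but the categorical wall-crossing makes sense without one. Individual equivalences across walls are known, by Halpern-Leistner \cite{HL} for moduli spaces on K3 surfaces and by Maulik, Shen, Yin and Zhang \cite{MSYZ} for all varieties of $\Kn$ type. Ploog \cite{Plo} showed that the autoequivalences of the surface act on the Hilbert scheme. The main result here organizes equivalences of this kind into one local system. It is defined over the whole period domain and not only near the large volume limit.

Some notation is needed for the statement. Let $X$ be projective of $\Kn$ type with $n\ge 2$ and Picard number $\rho$. Let $\Lambda$ be its extended Mukai lattice in the sense of Beckmann \cite{Bec}, and let $M$ be the algebraic part of the dual lattice $\Lambda^*$, which has signature $(2,\rho)$. The numerical condition of Bayer and Macr\`i which describes the walls of the ample cone makes sense for every vector of $\Lambda^*$, and the vectors satisfying it are called \emph{wall classes} (Definition \ref{def:wall}). Let $\mc P^+\subset M\otimes\C$ be the component containing the large volume limit of the set of vectors whose real and imaginary parts span a positive definite plane, and let
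\[ \Per=\mc P^+\setminus\bigcup_{\beta\in M\text{ a wall class}}\beta^\perp .\]
Finally let $G$ be the group of Hodge isometries of $\Lambda$ which preserve the orientation of positive 4-planes and act by $\pm1$ on $\Lambda^*/\Lambda$. The first theorem is proven as Theorem \ref{thm:main}.

\begin{thm}\label{thm:A}
Suppose that $\rho\ge 8$, or that $X=S^{[n]}$ for a K3 surface $S$ of Picard number at least $4$. There is a canonical $G$-equivariant local system of triangulated categories on $\Per$, and hence a homomorphism
\[ \Theta:\pi_1^{orb}(\Per/G)\to \Aut D^b(X),\]
with the following properties.
\begin{enumerate}[(i)]
\item An element lying over $\gamma\in G$ acts on the Looijenga--Lunts--Verbitsky algebra $\so(\Lambda_\Q)$ by conjugation by $\gamma$.
\item The loops around the large volume limit act by tensoring with line bundles.
\item At large volume in the ample cone of a birational model $X'$ the fiber is $D^b(X')$.
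\end{enumerate}
\end{thm}

Here a local system means a functor from the fundamental groupoid to the groupoid of categories and isomorphism classes of Fourier--Mukai equivalences. The main theorem of \cite{DeH} concerns K3 surfaces whose N\'eron--Severi lattice is generated by $-2$ curves meeting pairwise at most once. Three such curves span a negative semidefinite lattice, so all of those surfaces are covered. Restricting to large volume gives the compact analogue of the Bezrukavnikov--Okounkov action and shows that it has nontrivial monodromy (Corollary \ref{cor:flops}).

The remaining Picard numbers are reached by deformation, in Theorem \ref{thm:general}.

\begin{thm}\label{thm:B}
In a complete family of varieties of $\Kn$ type polarized by a lattice of any rank, the orbifold fundamental group attached to that lattice acts, with properties (i) and (ii), on the derived category of every member of a dense Zariski open set.
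\end{thm}

The special members of families of small Picard number are not treated, and neither is the quantum deformation of the Lie algebra itself.

The local system is built from the twisted Fourier--Mukai partners of $X$. These are indexed by certain isotropic vectors $f\in\Lambda$, called cusps, together with a K\"ahler class $y\in f^\perp$. Markman \cite{Mar24}, extending Buskin's method for K3 surfaces \cite{Bus}, constructed twisted vector bundles on products of two partners by deforming a bundle on a product of Hilbert schemes along twistor lines. Kapustka and Kapustka \cite{KK} showed that they induce equivalences. As constructed, the bundle depends on a twistor path. The technical core of this paper is the following, which is made precise in Theorem \ref{thm:kernels}.

\begin{thm}\label{thm:C}
Let $f,g\in M$ be cusps which are part of a basis of $\Lambda^*$, with $f\cdot g>0$, and let $y\in M_\R$ be a positive class orthogonal to both. Suppose that every wall class $\beta\in M\cap y^\perp$ has $(\beta\cdot f)(\beta\cdot g)>0$. Then there is a unique $y$-stable vector bundle whose Fourier--Mukai transform, shifted by $n$, is an equivalence $\Phi_{fg}$ between the two partners commuting with $\so(\Lambda_\Q)$. For three such cusps which are part of a basis, $\Phi_{fg}\Phi_{gh}\simeq\Phi_{fh}$.
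\end{thm}

Stability is proven by moving a potential wall along twistor lines until it meets the Hilbert--Chow wall of a Hilbert scheme, where it becomes a question about $-2$ classes on a K3 surface. The walls which cannot be moved there are removed using the cocycle relation. A true wall is then crossed by passing through an auxiliary partner which does not see it. This last idea is due to \cite{MSYZ}. What Theorem \ref{thm:C} adds is that the result does not depend on the partner and satisfies all the required relations.

Sections \ref{sec:lattices} and \ref{sec:background} collect background on lattices, Torelli theorems and hyperholomorphic bundles. Section \ref{sec:kernels} constructs the kernels at generic points and proves their uniqueness, and Section \ref{sec:walls} locates their walls. The action is constructed and the main theorems are proven in Section \ref{sec:construction}.

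\section{Extended Mukai Lattices and Cohomology}\label{sec:lattices}

\paragraph{The LLV algebra}
For a manifold $X$ of $\Kn$ type put
\[\tilde H(X)=\Q e\oplus H^2(X,\Q)\oplus\Q f,\]
where $H^2$ has the Beauville--Bogomolov form and $e,f$ are isotropic vectors orthogonal to it with $e\cdot f=1$. For a K3 surface this is the Mukai lattice, with $-f$ the class of a point. A class $b\in f^\perp/f$ defines the isometry
\[\exp(b):w\mapsto w+(w\cdot f)b-(w\cdot b)f-\tfrac12b^2(w\cdot f)f .\]
The Lie algebra $\so(\tilde H(X))$ acts on $H^*(X,\Q)$, compatibly with parallel transport \cite{LL,Ver96a}. Under this action $\exp(b)$ is the cup product with $e^b$, and the element which kills $H^2$ and scales $e,f$ by $-2,2$ is the grading operator centered in degree $2n$. The subalgebra $\so(H^2)$ acts by derivations, kills the Chern classes, and contains the Hodge operator after extending scalars.

\paragraph{Lattices}
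Fix one such $X$, and let $\delta\in H^2(X,\Z)$ be a parallel transport of half the exceptional divisor of a Hilbert scheme. Following \cite{Bec} put
\[\Lambda=\exp(\delta/2)\big(\Z e\oplus H^2(X,\Z)\oplus\Z f\big).\]
This is an even lattice of signature $(4,21)$ which does not depend on $\delta$. We orient its positive 4-planes by $(e+f,\omega,\operatorname{Re}\sigma,\operatorname{Im}\sigma)$, where $\omega$ is a K\"ahler class and $\sigma$ is the symplectic form. The group $\Lambda^*/\Lambda\simeq H_2(X,\Z)/H^2(X,\Z)$ is cyclic with the distinguished pair of generators $\pm\delta/(2n-2)$.

Let $v$ be a vector with $v^2=2n-2$. Gluing $v/(2n-2)$ to a distinguished generator gives an even unimodular lattice $\Gamma\supset\Lambda\oplus\Z v$ of signature $(5,21)$, and orthogonal projection identifies $\Gamma/\Z v$ with $\Lambda^*$. For $\alpha\in\Lambda^*$ let $\nu(\alpha)$ be the smallest square of a lift of $\alpha$ to $\Gamma$. Then $\alpha^2\le\nu(\alpha)\le\alpha^2+(n-1)/2$.

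\begin{defn}\label{def:wall}
A \emph{wall class} is a vector $\beta\in\Lambda^*$ with $\beta^2<0$ and $\nu(\beta)\ge-2$. A \emph{cusp} is an isotropic vector of $\Lambda$ which is primitive in $\Lambda^*$. A sequence of vectors is \emph{primitive} if it is part of a basis of $\Lambda^*$.
\end{defn}

Put $C=(n+3)/2$. Wall classes satisfy $-C\le\beta^2<0$, and those which lie in $\Lambda$ are its $-2$ classes.

\paragraph{Pairs and triples of cusps}
Let $f,g$ be cusps with $f\cdot g>0$. The orthogonal projection $\pr_{fg}$ to $\spn{f,g}^\perp$ satisfies
\begin{equation}\label{eq:pr}
\pr_{fg}(\alpha)^2=\alpha^2-\frac{2(\alpha\cdot f)(\alpha\cdot g)}{f\cdot g}.
\end{equation}
We say that $\beta$ \emph{separates} $f$ and $g$ if $(\beta\cdot f)(\beta\cdot g)\le0$. In that case $\pr_{fg}(\beta)^2\ge\beta^2$.

\begin{defn}\label{def:long}
A primitive pair or triple of cusps with positive pairwise products is \emph{admissible} if no $-2$ class in its span separates two of its members. If $(f,g)$ is admissible and $(f,g,\alpha)$ is primitive, then $\alpha$ is \emph{long} for $(f,g)$ if
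\[\nu(\alpha)-\frac{2(\alpha\cdot f)(\alpha\cdot g)}{f\cdot g}<-2 .\]
\end{defn}

A primitive pair is admissible exactly when $f\cdot g\ge2$. A primitive triple whose pairs are admissible is admissible if each member projects to a vector of square less than $-2$ in the complement of the other two. A class with $\pr_{fg}(\alpha)^2<-C$ is long.

\begin{lem}\label{lem:extend}
Let $L\subset\Lambda^*$ be primitive of signature $(1,k)$ with $k\le2$, and let $\tilde L\subset\Gamma$ be its preimage. Every homomorphism $\tilde L\to\Z$ is the pairing with an isotropic vector $w\in\Gamma$ such that $\tilde L\oplus\Z w$ is primitive.
\end{lem}
\begin{proof}
The lattice $\tilde L^\perp$ is even and indefinite of rank at least $22$, and its discriminant group has at most $4$ generators. So it contains a hyperbolic plane $U=\spn{u_1,u_2}$ \cite[Cor.~1.13.5]{Nik}. Since $U^\perp$ is unimodular, some $w_0\in U^\perp$ induces the homomorphism. Take $w=w_0+u_1-\frac12w_0^2\,u_2$.
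\end{proof}

If the homomorphism kills $v$, then $w$ is a cusp and $L\oplus\Z w$ is primitive in $\Lambda^*$.

\section{Hyperk\"ahler Manifolds and Twisted Sheaves}\label{sec:background}

\paragraph{The manifold at a cusp}
Let $f$ be a cusp. A \emph{point} for $f$ is a pair $(\sigma,y)$ of a period $\sigma\in\Lambda_\C$, with $\sigma^2=0$ and $\sigma\cdot\bar\sigma>0$, and a real vector $y\perp\sigma$ with $y^2>0$, both orthogonal to $f$. We require that $(x,y,\operatorname{Re}\sigma,\operatorname{Im}\sigma)$ be positively oriented for $x\perp\sigma,y$ with $x^2>0$ and $x\cdot f>0$. This sign condition is the same for cusps with positive product.

Put $M_\sigma=\Lambda^*\cap\sigma^\perp$. The point is \emph{projective} if $M_\sigma$ is nondegenerate with two positive directions and $y\in M_\sigma\otimes\R$. It is \emph{$L$-generic} if $M_\sigma\cap y^\perp=L$.

The lattice $H_f=(\Lambda\cap f^\perp)/\Z f$ is a $\Kn$ lattice. It inherits an orientation and a pair of generators of its discriminant group, and these single out a component of the moduli space of $H_f$-marked manifolds \cite[\S 9]{Mar11}. By the Torelli theorem \cite[Thm.~5.16]{Mar11}, the members of this component with period $\sigma$ correspond, by taking K\"ahler cones, to the chambers of the positive cone. The chambers are cut out by the wall classes of type $(1,1)$ \cite{BM,BHT,Mon,AV}.

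So if no wall class is orthogonal to $f$, $\sigma$ and $y$, there is a marked manifold
\[X_f=X_f(\sigma,y)\]
in this component with period $\sigma$ and K\"ahler class $y$. It is unique up to a unique isomorphism, because automorphisms act faithfully on $H^2$ \cite{Bea,HT}.

\paragraph{Twisted sheaves}
A class $B\in H^2(X_f,\mc O)$ defines the category of sheaves twisted by $\exp(2\pi iB)$. A $B$-twisted vector bundle has an underlying smooth bundle and so a Chern character, and the $(0,2)$ part of its \emph{slope} $c_1/\rk$ is $B$ (see \cite{HS}). For each $\ell\in H^2(X_f,\Z)$ there is a unique $\ell^{0,2}$-twisted line bundle $\mc L_\ell$ with first Chern class $\ell$.

A \emph{frame} at $f$ is a vector $e=\exp(b)e_0$, where $e_0\in\Lambda$ is isotropic with $e_0\cdot f=1$ and $b\in H_f^*$ represents the element of order 2 of $H_f^*/H_f$. A frame identifies $\Lambda_\Q$ with $\tilde H(X_f)$, so that $\so(\Lambda_\Q)$ acts on $H^*(X_f,\Q)$. Define $B_f\in H^{0,2}(X_f)$ by $B_f\cdot\sigma=-e\cdot\sigma$. At a projective point $X_f$ is projective and $B_f$ is the $(0,2)$ part of a rational class, and we put
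\[D_f=D_f(\sigma,y)=D^b(X_f,B_f).\]
Any other frame is $\exp(\ell)e$ with $\ell\in H_f$. Tensoring with $\mc L_\ell$ identifies its category with that of $e$ and intertwines the two actions of $\so(\Lambda_\Q)$. We make these identifications, so $D_f$ does not depend on the frame. For the manifold $X$ used to define $\Lambda$, the vector $e$ is a frame at $f$ with $B_f=0$.

\paragraph{Hyperholomorphic bundles}
We need the following results of Verbitsky.

\begin{thm}\label{thm:verb}
Let $Y$ be a compact hyperk\"ahler manifold of complex dimension $2m$, not necessarily irreducible, with twistor family $\pi:\mc Y\to\PP^1$.
\begin{enumerate}[(i)]
\item A slope stable twisted bundle $E$ with $SU(2)$-invariant $c_2(\mc End\,E)$ has a projectively hyperholomorphic connection, which makes it a stable twisted bundle on every fiber of $\pi$ \cite{Ver96b}, \cite[\S 6]{Mar20}.
\item If $F$ is hyperholomorphic then $h^i(F)$ is the same on all fibers, and $R^i\pi_*F$ is a sum of copies of $\mc O(i)$ \cite[Cor.~8.1]{Ver96b}, \cite[Prop.~6.3]{Ver08}.
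\item For such $F$ the map $\bar\sigma^k:H^{m-k}(F)\to H^{m+k}(F)$ is an isomorphism \cite[Thm.~4.2A]{Ver96b}.
\item A very general manifold of $\Kn$ type has no proper analytic subset of positive dimension \cite{Ver98}.
\end{enumerate}
\end{thm}

\section{Fourier--Mukai Kernels and Hilbert Schemes}\label{sec:kernels}

\subsection{Kernels}

Let $(f,g)$ be admissible. Both $H^2(X_f,\Q)$ and $H^2(X_g,\Q)$ are identified with $\spn{f,g}^\perp$.

\begin{defn}\label{def:kernel}
A \emph{kernel} for $(f,g)$ at a point $(\sigma,y)$ where $X_f$ and $X_g$ are defined is a $(B_f,-B_g)$-twisted vector bundle $E$ on $X_f\times X_g$ such that
\begin{enumerate}[(a)]
\item $E$ is slope stable for the K\"ahler class $(y,y)$,
\item the map $H^*(X_g)\to H^*(X_f)$ given by $\ch(E)\sqrt{\td}$ commutes with $\so(\Lambda_\Q)$,
\item the slices $E_z=E|_{X_f\times z}$ are simple, and $\Ext^*(E_z,E_{z'})=0$ for $z\neq z'$.
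\end{enumerate}
At a projective point $\Phi_{fg}:D_g\to D_f$ denotes the Fourier--Mukai transform of $E[n]$.
\end{defn}

Equalities of functors will mean isomorphisms of their Fourier--Mukai kernels. Let $e_f,e_g$ be frames and define $b,b'$ by $\exp(b)e_f=g/(f\cdot g)$ and $\exp(b')e_g=f/(f\cdot g)$.

\begin{lem}\label{lem:basic}
Let $E$ be a kernel for $(f,g)$.
\begin{enumerate}[(i)]
\item The slope of $E$ is $(b,-b')$, the slices have $\ch(E_z)\sqrt{\td}=\rk(E)e^b$, and $c_2(\mc End\,E)$ is invariant under the diagonal action of $\so(\spn{f,g}^\perp)$.
\item At a projective point $\Phi_{fg}$ is an equivalence, and its inverse is given by the kernel $E^\vee$ for $(g,f)$.
\item At a projective point, the set of $y'\in M_\sigma\otimes\R\cap\spn{f,g}^\perp$ at which the same manifolds and the same bundle form a kernel is open and convex.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), which follows \cite{Mar24}, consider $\kappa=e^{(-b,b')}\ch(E)\sqrt{\td}$. By (b) it intertwines the actions of $\so(\Lambda_\Q)$ obtained by using $g/(f\cdot g)$ and $f/(f\cdot g)$ in place of the frames. So it is invariant under $\so(\spn{f,g}^\perp)$ and reverses the grading. The latter means that $\kappa\in\bigoplus_jH^j\otimes H^j$. Thus $\kappa$ has no component in $H^2(X_f\times X_g)$ and is constant on slices, which gives all three claims.

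Part (ii) follows from (c) by the twisted Bondal--Orlov criterion \cite[Thm.~3.2.1]{Cal}, as the canonical bundles are trivial.

For (iii), let $F\subset E$ be a subsheaf of intermediate rank. Let $d(F)\in\spn{f,g}^\perp$ be the sum of the two components of the slope of $F$ minus the slope of $E$. These vectors lie in a fixed lattice in $M_\sigma\otimes\Q$. By the Fujiki relation, stability at $y'$ says that $d(F)\cdot y'<0$ for all $F$, which is a convex condition. Since $\mc Hom(E,F)\subset\mc End\,E$, the numbers $d(F)\cdot y'$ are bounded above for each ample $y'$. Apply this at the vertices of a small simplex around $y$. It follows that only finitely many of the vectors $d(F)$ can be nonnegative somewhere in a smaller neighborhood of $y$, and so stability is open. The K\"ahler cones are open and convex as well.
\end{proof}

\subsection{Kernels near the Hilbert--Chow wall}

The bundle below is Markman's \cite{Mar24}, and the proof of stability follows Stapleton \cite{Sta}. The point of the proposition is that it can be placed on a prescribed hyperplane.

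\begin{prop}\label{prop:hilb}
Let $L$ be the span of an admissible pair or triple $(f_i)$, or let $L=\spn{f_1,f_2,\alpha}$ with $\alpha$ long for an admissible pair $(f_1,f_2)$. There is a projective point orthogonal to $L$ at which all the pairs $(f_i,f_j)$ have kernels. For a triple these satisfy $\Phi_{12}\Phi_{23}=\Phi_{13}$.
\end{prop}
\begin{proof}
\emph{Step 1: a Mukai lattice.} In the last case let $\tilde\alpha\in\Gamma$ be a lift of square $\nu(\alpha)$. Lemma \ref{lem:extend} gives an isotropic $w\in\Gamma$ with $w\cdot v=1$ which is orthogonal to the $f_i$ and to $\tilde\alpha$. Put $\Lambda_0=\spn{v,w}^\perp$ and $\delta=v-(2n-2)w$. Then $\Lambda=\Lambda_0\oplus\Z\delta$, the lattice $\Lambda_0$ is even unimodular of signature $(4,20)$, and $\delta/(2n-2)$ is a distinguished generator.

Let $L_0\subset\Lambda_0$ be spanned by the $f_i$ and, in the last case, by $c=\tilde\alpha-(\tilde\alpha\cdot v)w$. It is primitive. We have $\alpha\in c+\Q\delta$ and $c^2=\nu(\alpha)$, so $\pr_{f_1f_2}(c)^2<-2$ because $\alpha$ is long. In every case $L_0$ has signature $(1,k)$, and by \eqref{eq:pr} no $-2$ class of $L_0$ separates two of the $f_i$.

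Choose $w_1\in\Lambda_0$ with $w_1\cdot f_i=1$ for all $i$ whose projection $y_0$ to $L_0^\perp$ has positive square. Take $\sigma\in\Lambda_0\otimes\C$ very general among periods orthogonal to $L_0$ and $w_1$, and change the sign of $y_0$ if necessary so that $(\sigma,y_0)$ is a point. The algebraic classes of $\Lambda_0$ orthogonal to $y_0$ are then exactly $L_0$.

\emph{Step 2: K3 surfaces.} There is a K3 surface $S_1$ with Mukai lattice $(\Lambda_0,\sigma)$ and point class $-f_1$ on which $y_0$ induces an ample class. Let $F$ be a slope semistable sheaf with Mukai vector $f_j$, where $j\neq1$, and let $F_l$ be the double duals of its stable factors. Their Mukai vectors $a_l$ lie in $L_0$, satisfy $a_l^2\ge-2$ and $a_l\cdot f_1>0$, and
\[f_j=\sum a_l+mf_1,\qquad m\ge0.\]
We have $a_l\cdot f_j\ge0$, with equality only if $a_l$ is proportional to $f_j$. For $a_l^2=-2$ this holds because $a_l$ does not separate, and otherwise because $L_0$ is Lorentzian. Pairing the sum with $f_j$ shows that $F$ is a slope stable vector bundle. So the moduli space $S_j$ is a K3 surface \cite{Muk}, which is fine because of $w_1$. The universal bundle shifted by $1$ gives an equivalence $\phi_{1j}:D^b(S_j)\to D^b(S_1)$. We use it to identify the Mukai lattice of $S_j$ with $\Lambda_0$, so that its point class is $-f_j$. Put $\phi_{11}=\mathrm{id}$ and $\phi_{ij}=\phi_{1i}^{-1}\phi_{1j}$.

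Take a geometric stability condition on $S_1$ whose central charge has imaginary part a positive multiple of $y_0$. Its stable objects of phase 1 are the skyscraper sheaves and the shifts by 1 of the slope stable bundles with Mukai vector in $y_0^\perp$ \cite[Prop.~2.2]{Huy08}. So on $S_j$ the skyscraper sheaves are stable of phase 1 for the induced stability condition, which is therefore geometric \cite[Prop.~10.3]{Bri}. Hence $y_0$ is ample on each $S_j$, and the same description holds there. In particular $\phi_{ij}$ sends skyscraper sheaves to shifts by 1 of slope stable bundles whenever $i\neq j$.

\emph{Step 3: Hilbert schemes.} Let $p$ and $q$ be the maps from the isospectral Hilbert scheme to $S_i^n$ and $S_i^{[n]}$. The map $q$ is finite and flat, and $(q_*Lp^*(-))^{\mathfrak S_n}$ is an equivalence \cite{BKR,Hai}. Conjugating $\phi_{ij}^{\boxtimes n}$ by it gives equivalences $\Phi_{ij}:D^b(S_j^{[n]})\to D^b(S_i^{[n]})$ which are compatible with composition \cite{Plo}. A skyscraper sheaf on $S_j^{[n]}$ corresponds to a finite length sheaf on $S_j^n$, which $\phi_{ij}^{\boxtimes n}$ sends to a vector bundle shifted by $n$. So $\Phi_{ij}$ is the transform of $E_{ij}[n]$ for a vector bundle $E_{ij}$, and (c) holds.

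Mark the Hilbert schemes by sending half the exceptional divisor to $\delta$. By \cite{Tae} the map on cohomology intertwines the LLV algebras through an isometry of the spaces $\tilde H$. Up to sign, this isometry is the conjugate by $\exp(\pm\delta/2)$ of the extension of $\phi_{ij}$ which fixes $\delta$ \cite[Thm.~12.2]{Mar21}, \cite[Thm.~7.4]{Bec}. This is (b) for the frames $\exp(\mp\delta/2)e_i$, where $e_i$ is the class $1\in H^0(S_i)$.

\emph{Step 4: stability.} Consider the slice of $E_{ij}$ over a reduced subscheme of $S_j$. Its pullback to the locus of distinct points in $S_i^n$ is
\[\bigoplus_{\tau\in\mathfrak S_n}F_{\tau(1)}\boxtimes\dots\boxtimes F_{\tau(n)},\]
where the $F_l$ are pairwise nonisomorphic stable bundles of the same slope. The summands are stable and pairwise nonisomorphic, and $\mathfrak S_n$ permutes them transitively. So an invariant subsheaf of intermediate rank has strictly smaller $y_0$-slope. The diagonals have codimension 2 and $y_0\cdot\delta=0$, so the slice is stable for the nef class $y_0$. The general slice in the other direction is dual to a slice of $E_{ji}$, and so is also stable.

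Thus $d(F)\cdot y_0<0$ for all $F\subset E_{ij}$ of intermediate rank. These numbers are bounded away from zero because $y_0$ is rational. For $m\gg0$ the class $y_1=my_0-\delta$ is ample on all the Hilbert schemes. In the last case we first add to it the multiple of $\pr_{f_1f_2}(c)$ which makes it orthogonal to $\alpha$. Since $d(F)\cdot y_1$ is bounded above, (a) holds at $y=y_0+\epsilon y_1$ for small $\epsilon>0$.
\end{proof}

\subsection{Twistor transport}

\begin{const}\label{const:twistor}
Let $L\subset\Lambda^*$ be primitive of signature $(1,k)$ with $k\le2$. Suppose given finitely many kernels for pairs of cusps in $L$ at one projective point orthogonal to $L$. We carry them simultaneously to any $L$-generic point.

By Lemma \ref{lem:basic}(iii) we may assume that the initial point $(\sigma,y)$ is $L$-generic. By Lemma \ref{lem:basic}(i) and Theorem \ref{thm:verb}(i), each bundle extends over the twistor line of the 3-plane spanned by $\sigma$ and $y$. Its twist is the $(0,2)$ part of $(b,-b')$, which is $(B_f,-B_g)$ because the periods stay orthogonal to $f$ and $g$. Conditions (a) and (b) persist, and so does (c), by Theorem \ref{thm:verb}(ii) applied to $E_z^\vee\otimes E_{z'}$.

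Call a period $\sigma'$ generic if $M_{\sigma'}=L$. All but countably many periods on the twistor line of an $L$-generic point are generic. At a generic period every rational $(1,1)$ class is orthogonal to $L^\perp$. So neither the K\"ahler condition nor stability depends on $y'\in L^\perp$, and we may change to any other twistor line in $L^\perp$ through $\sigma'$.

Any two generic periods are joined by a chain of such lines meeting at generic periods (cf.\ \cite[\S 3]{Huy12}). Indeed, nearby planes $\spn{a,b}$ and $\spn{a',b'}$ are joined through $\spn{a,b,c}$, $\spn{a,b',c}$ and $\spn{a',b',c}$ with $c$ very general, and the period domain is connected. Finally, every $L$-generic point lies on the twistor line of a point with generic period.
\end{const}

\begin{lem}\label{lem:rigid}
Let $\Psi:D_f(\sigma,y)\to D_f(\sigma,y')$ be a Fourier--Mukai equivalence which commutes with $\so(\Lambda_\Q)$ and sends every skyscraper sheaf to an object with finite support. Then the two marked manifolds coincide and $\Psi$ is a shift.
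\end{lem}
\begin{proof}
By \cite[Lem.~4.5, Cor.~5.23, Cor.~6.14]{Huy06}, whose proofs apply to twisted sheaves, $\Psi$ is the composite of a shift, an isomorphism, and the tensor product with some $\mc L_\ell$. Commuting with the grading forces $\ell=0$. Commuting with the cup products forces the isomorphism to preserve the markings.
\end{proof}

\begin{prop}\label{prop:unique}
At a projective point there is at most one kernel for $(f,g)$.
\end{prop}
\begin{proof}
Let $E,E'$ be kernels with equivalences $\Phi,\Phi'$, and put $\Psi=\Phi'^{-1}\Phi$. The support of $\Psi(\mc O_z)$ is
\[Z_z=\{z'\in X_g\mid H^*(X_f,E_{z'}'^{\vee}\otimes E_z)\neq0\}.\]
We first show that $Z_z\neq X_g$. Near a general point $z'$ the complex $\Psi(\mc O_z)$ is a sum of shifts of free sheaves. So $\Ext^2(\mc O_{z'},\mc O_{z'})$ acts by zero on
\[\Ext^*(\mc O_{z'},\Psi(\mc O_z))=H^*(X_f,E_{z'}'^{\vee}\otimes E_z).\]
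The cup product with $\bar\sigma$ is the action of an element of $\Ext^2(E'_{z'},E'_{z'})=\Ext^2(\mc O_{z'},\mc O_{z'})$, so it vanishes. By Theorem \ref{thm:verb}(iii) the cohomology is concentrated in degree $n$. By Lemma \ref{lem:basic}(i) its Euler characteristic is $\rk(E)\rk(E')\int e^{-b}e^b=0$. Thus $z'\notin Z_z$.

Now transport both kernels to a very general period, with $L=\spn{f,g}$. By Theorem \ref{thm:verb}(ii) the subset $Z_z$ of the underlying smooth manifold does not change, and it is analytic for every complex structure along the way. So it is finite by Theorem \ref{thm:verb}(iv). By Lemma \ref{lem:rigid} the functor $\Psi$ is a shift, and hence $E\simeq E'$.
\end{proof}

\begin{prop}\label{prop:cocycle}
Let $(f_1,f_2,f_3)$ be admissible. If $(f_1,f_2)$ and $(f_2,f_3)$ have kernels at a projective point, then so does $(f_1,f_3)$, and $\Phi_{12}\Phi_{23}=\Phi_{13}$.
\end{prop}
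\begin{proof}
Let $L=\spn{f_1,f_2,f_3}$ and suppose first that the point is $L$-generic. By uniqueness we may use the three kernels $E_{ij}$ transported from Proposition \ref{prop:hilb}. On the triple product put $F=E_{12}\otimes E_{23}\otimes E_{13}^\vee$. Its first Chern class has components in $L_\Q$, so $F$ is hyperholomorphic along each twistor line used. Cup product and restriction to a copy of the middle factor give a pairing
\begin{equation}\label{eq:pairing}
H^n(F)\otimes H^n(F^\vee)\to H^{2n}(X_{f_2},\mc O).
\end{equation}
Over a twistor line this is a map $\mc O(n)^{a}\otimes\mc O(n)^{a'}\to\mc O(2n)$ by Theorem \ref{thm:verb}(ii), so it is a constant matrix.

Let $K=Rp_{13*}(E_{12}\otimes E_{23})[n]$. Then $H^n(F)=\Hom(E_{13},K)$, and $H^n(F^\vee)=\Hom(K,E_{13})$ by relative duality. The pairing \eqref{eq:pairing} is the trace of the composite. It is nonzero on the Hilbert schemes, where $K\simeq E_{13}$, and so it is nonzero at our point. Hence the simple bundle $E_{13}$ is a summand of $K$. But $K$ defines an equivalence and so is indecomposable. Thus $K\simeq E_{13}$.

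In general let $y'$ run over the $L$-generic classes near $y$. The two given kernels are kernels at $y'$, so the kernel for $(f_1,f_3)$ at $y'$ is their composite and does not depend on $y'$. By convexity it is a kernel at $y$.
\end{proof}

\section{Walls for Kernels}\label{sec:walls}

Fix an admissible pair $(f,g)$. A primitive lattice $L=\spn{f,g,\alpha}$ of signature $(1,2)$ is called \emph{transparent} for $(f,g)$ if a kernel exists at some projective point orthogonal to $L$. By Construction \ref{const:twistor} one then exists at every $L$-generic point. By Proposition \ref{prop:hilb}, $L$ is transparent if $\alpha$ is long.

\begin{lem}\label{lem:spread}
Let $(\sigma,y)$ be a projective point for $(f,g)$. If every primitive $\spn{f,g,\alpha}\subset M_\sigma\cap y^\perp$ is transparent, then there is a kernel at $(\sigma,y)$.
\end{lem}
\begin{proof}
Work in the Lorentzian space $M_\sigma\otimes\R\cap\spn{f,g}^\perp$. Classes which are not long have $\pr_{fg}(\alpha)^2\ge-C$, so their hyperplanes are locally finite in the positive cone. Hence $y$ has a convex neighborhood which meets only transparent hyperplanes. Kernels exist at its $\spn{f,g}$-generic points, by Proposition \ref{prop:hilb} and Construction \ref{const:twistor}, and at the generic points of its rational hyperplanes.

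So they exist all along any segment which avoids the rational subspaces of codimension 2. They are constant along it by Lemma \ref{lem:basic}(iii) and Proposition \ref{prop:unique}. Any two generic points are joined by two such segments. Thus one bundle is a kernel at all generic points near $y$, and by convexity at $y$.
\end{proof}

The next lemma treats cusps $h$ with $f\cdot h$ large, by moving $h$ in small steps until the hyperplane becomes long.

\begin{lem}\label{lem:high}
Let $f$ be a cusp, let $(f,\alpha)$ be primitive, and let $t_0\in\Q$ satisfy $(\alpha-t_0f)^2<0$. Suppose that every wall class $\beta=k\alpha+lf$ has $(\beta\cdot f)(kt_0+l)>0$. Then there is an $R$ such that $\spn{f,h,\alpha}$ is transparent for $(f,h)$ whenever $h$ is a cusp with $(f,h,\alpha)$ primitive, $f\cdot h\ge R$ and $\alpha\cdot h=t_0\,f\cdot h$.
\end{lem}
\begin{proof}
Write $r=f\cdot h$ and $t=(\alpha\cdot h)/r$, so that $\pr_{fh}(\alpha)^2=(\alpha-tf)^2$. If $\alpha\cdot f=0$ then $\alpha$ is not a wall class, and so it is long. Otherwise we may assume $\alpha\cdot f>0$. Choose $t_1>t_0$ with $(\alpha-tf)^2<-C$ for $t\ge t_1-1$, and let $I=[t_0,t_1]$. By hypothesis $kt+l\neq0$ for all $t\in I$ and all wall classes $k\alpha+lf$.

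For $t,t'\in I$ and $\epsilon>0$ consider the quadratic form
\[Q(\beta)=\beta^2-2(kt+l)(kt'+l)/\epsilon,\qquad\beta=k\alpha+lf.\]
We claim that there are $\epsilon_0,\eta>0$ such that, for $|t-t'|\le\eta$ and $\epsilon_0/2\le\epsilon\le\epsilon_0$, the form $Q$ is negative definite and
\begin{equation}\label{eq:long}
Q(\beta)+\nu(\beta)-\beta^2<-2\quad\text{for all }0\neq\beta\in\spn{f,\alpha}.
\end{equation}
First let $t=t'$. For small $\epsilon$ the form is negative definite uniformly in $t$, and it decreases as $\epsilon$ does. So only finitely many $\beta$ are in question. If $kt+l$ has no zero on $I$, then \eqref{eq:long} holds for small $\epsilon$. If it has a zero, then $\beta^2<0$ and $\beta$ is not a wall class, so $\nu(\beta)<-2$ and \eqref{eq:long} holds for all $\epsilon$. The claim follows by compactness.

Now fix a large $r$. We prove transparency for all $h$ with $f\cdot h=r$ and $t\in I$, by descending induction on $rt$. For $t\ge t_1-1$ the class $\alpha$ is long. Otherwise put $t'=t+1/r$ and choose an integer $m\ge2$ with $\epsilon=m/r^2\in[\epsilon_0/2,\epsilon_0]$. Lemma \ref{lem:extend} gives a cusp $h'$ such that $(f,\alpha,h,h')$ is primitive and
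\[h'\cdot f=r,\qquad h'\cdot\alpha=rt',\qquad h'\cdot h=m.\]
By \eqref{eq:pr} we have $\pr_{hh'}(\beta)^2=Q(\beta)$, so $L'=\spn{f,\alpha,h,h'}$ has signature $(1,3)$. The triple $(f,h',h)$ is admissible, since its three projections have squares $Q(f)$, $-2m$ and $-2m$. Choose a projective $L'$-generic point.

By \eqref{eq:long} every primitive $\beta\in\spn{f,\alpha}$ is long for $(h',h)$. So this pair has a kernel there by Lemma \ref{lem:spread}.

For the pair $(f,h')$ the classes to check are $k\alpha+k'h$. The case $k'=0$ is the inductive hypothesis. Computing the discriminant of $L'$ in two ways shows that the negative definite lattice $\pr_{fh'}\spn{\alpha,h}$ has determinant $\epsilon^2r^2\det Q$. So for $k'\neq0$
\[-\pr_{fh'}(k\alpha+k'h)^2\ge\frac{\epsilon^2r^2\det Q}{|(\alpha-t'f)^2|}>C\]
once $r$ is large, and these classes are long. Thus $(f,h')$ has a kernel at the same point. By Proposition \ref{prop:cocycle}, so does $(f,h)$.
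\end{proof}

\begin{thm}\label{thm:kernels}
Let $(f,g)$ be a primitive pair of cusps with $f\cdot g>0$, and let $(\sigma,y)$ be a projective point for them. Suppose that no wall class in $M_\sigma\cap y^\perp$ separates $f$ and $g$. Then there is a unique kernel at $(\sigma,y)$, and it is locally constant in $y$. If $(f,g,h)$ is a primitive triple whose pairs satisfy these hypotheses, then $\Phi_{fg}\Phi_{gh}=\Phi_{fh}$.
\end{thm}
\begin{proof}
The pair and the triple are admissible. By Lemma \ref{lem:basic} and Propositions \ref{prop:unique} and \ref{prop:cocycle}, only existence remains. By Lemma \ref{lem:spread} it is enough to show that a primitive $L=\spn{f,g,\alpha}$ of signature $(1,2)$ is transparent if none of its wall classes separates $f$ and $g$.

Put $x=f+g$. For a large integer $N$, Lemma \ref{lem:extend} gives a cusp $h$ which pairs with $L$ as $Nx$ does, such that $L'=L\oplus\Z h$ is primitive. Since $(h-Nx)^2<0$, the lattice $L'$ has signature $(1,3)$. The triple $(f,h,g)$ is admissible, since its projections have squares $-2f\cdot g$, $-2N^2f\cdot g$ and $-2f\cdot g$. Choose a projective $L'$-generic point.

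The lattices to check for $(f,h)$ are $\spn{f,h,\alpha_1}$, with $(f,\alpha_1)$ primitive in $L$. Put $t_0=(\alpha_1\cdot x)/(f\cdot x)$. The vectors $\alpha_1-t_0f$ lie in a negative definite lattice in $x^\perp$ which does not depend on $N$. So all but a fixed finite set of the $\alpha_1$ modulo $f$ are long.

A wall class $\beta=k\alpha_1+lf$ pairs with $f$ and $g$, and hence with $x$, with the same sign. Also $kt_0+l=(\beta\cdot x)/(f\cdot x)$. So Lemma \ref{lem:high} covers the remaining $\alpha_1$ when $N$ is large, and $(f,h)$ has a kernel at our point. The same argument applies to $(g,h)$. Proposition \ref{prop:cocycle} then gives a kernel for $(f,g)$ at a point orthogonal to $L$.
\end{proof}

\section{Construction of Action}\label{sec:construction}

Now let $X$ be projective with period $\sigma$, and put $M=M_\sigma$ and $A=M\cap\Lambda$. From here on all cusps and wall classes lie in $M$. Until Theorem \ref{thm:general} we assume
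\begin{equation}\label{eq:hyp}
\rho\ge8,\quad\text{or}\quad\rho\ge5\text{ and }A\text{ contains a unimodular hyperbolic plane.}
\end{equation}
On a Hilbert scheme $\delta$ is algebraic, so $\exp(\delta/2)e$ and $f$ span such a plane. Thus \eqref{eq:hyp} covers both cases of Theorem \ref{thm:A}.

\subsection{Visible cusps}

\begin{defn}
Let $\Omega=x+iy\in\Per$, and let $f$ be a cusp with $f\cdot y=0$ and $f\cdot x>0$. A wall class $\beta\perp y$ \emph{blocks} $f$ if $(\beta\cdot x)(\beta\cdot f)\le0$. If no wall class does, then $f$ is \emph{visible} at $\Omega$, and $(\Omega,f)$ is a \emph{marked point}.
\end{defn}

At a marked point the category $D_f(\sigma,y)$ is defined. Two cusps visible at $\Omega$ are not separated by any wall class orthogonal to $y$. So Theorem \ref{thm:kernels} applies to all primitive pairs and triples of cusps visible at one point.

If $\beta$ blocks $f$ then
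\begin{equation}\label{eq:block}
\beta'=\beta-\frac{\beta\cdot x}{f\cdot x}f\quad\text{satisfies}\quad\beta'\perp x,y\quad\text{and}\quad\beta'^2\ge-C.
\end{equation}
So blocking classes are bounded modulo $\R f$, uniformly in $f$ and locally uniformly in $\Omega$.

A \emph{box} is a product $V_x\times V$ of convex open sets of values of $x$ and of $y$, with compact closure in $\Per$. If $\beta^\perp$ meets $V$ then the sign of $\beta\cdot x$ is constant on $V_x$, and the same holds for cusps. So within a box visibility depends only on $y$. By \eqref{eq:block}, a cusp $f$ which is visible somewhere in the box is visible exactly on the complement of a finite arrangement of rational hyperplanes in $V\cap f^\perp$.

\begin{lem}\label{lem:sieve}
Let $L\subset M$ be primitive of rank at most $4$. Every open cone in $M_\R$ which contains a nonzero isotropic vector contains arbitrarily large cusps $g$ with $L\oplus\Z g$ primitive. They may be chosen outside any finite union of proper subspaces.
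\end{lem}
\begin{proof}
We need an isotropic $g\in A$ which is nonzero in $M/(L+pM)$ for every prime $p$. Each prime can be dealt with separately, as follows. Since $M/A$ is cyclic, the image of $A$ in $M/(L+pM)$ has dimension at least $\rho-3$. If $A$ contains a hyperbolic plane, it is spanned by isotropic vectors, and one of them has nonzero image. If $\rho\ge8$, take five vectors with independent images. Their $\Z_p$-span contains a primitive isotropic vector, which has nonzero image.

By weak approximation there is a primitive isotropic $g_1\in A$ in the cone, outside $L_\Q$ and the given subspaces, which is nonzero in $M/(L+pM)$ for all $p$ dividing $(2n-2)\operatorname{disc}(A)$. Let $\Sigma$ be the finite set of primes at which it is zero.

For $p\in\Sigma$ the lattice $A\otimes\Z_p=M\otimes\Z_p$ is unimodular. The complement of $g_1$ in it is $\Z_pg_1\oplus K$ with $K$ unimodular of rank $\rho\ge5$. So $K$ is spanned by isotropic vectors, and one of them is nonzero in $M/(L+pM)$. The rational form $g_1^\perp/g_1$ is indefinite of rank at least 5, and so is isotropic. Weak approximation now gives an isotropic $g_2\in A\cap g_1^\perp$, outside $L_\Q+\Q g_1$, which is nonzero at all $p\in\Sigma$.

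The isotropic vector $g=kg_1+g_2$ is nonzero at the primes of $\Sigma$. It is also nonzero at each prime where $g_1$ and $g_2$ are independent modulo $L$. Each of the finitely many remaining primes excludes at most one residue of $k$. Any large $k$ avoiding these residues will do.
\end{proof}

\begin{lem}\label{lem:aux}
Let $x_0+iy_0$ lie in a box, and let $V(\epsilon)$ be the Euclidean ball of radius $\epsilon$ around $y_0$. There is a constant $c\ge1$ such that the following holds for all small $\epsilon$. Let $L\subset M$ be primitive of rank at most $4$, let $L_1,\dots,L_m\subset L$ be primitive, and let $y_i\in V(\epsilon)\cap L_i^\perp$. Then there are a cusp $g$ with $L\oplus\Z g$ primitive and points $y_i'\in V(c\epsilon)\cap L_i^\perp$ at which $g$ is visible. Finitely many cusps of $L_i$ which are visible at $y_i$ may be required to be visible at $y_i'$.
\end{lem}
\begin{proof}
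Subtracting a multiple of $y_0$ from $x_0$ does not change visibility near $y_0$, so assume $x_0\perp y_0$. Choose $x$ within $\epsilon$ of $x_0$ which is orthogonal to no nonzero vector of $M$. Since $\rk M\ge7$ there is a $u$ orthogonal to $x$, $y_0$ and $L$ with $u^2=-x^2$. Its norm is bounded independently of $L$.

The vector $\hat g=x+u$ is isotropic, does not lie in $L_\R$, and pairs with $L$ as $x$ does. As $\hat g\cdot y_i=O(\epsilon)$, the point $y_i''=y_i+(\hat g\cdot y_i/x^2)u$ is within $O(\epsilon)$ of $y_0$. It is orthogonal to $L_i$ and $\hat g$.

Lemma \ref{lem:sieve} gives cusps $g_j$ with $L\oplus\Z g_j$ primitive and $g_j/\lambda_j\to\hat g$, where $\lambda_j\to\infty$. Choose $y_{ij}\to y_i''$ with $M\cap y_{ij}^\perp=L_i\oplus\Z g_j$.

Suppose that for infinitely many $j$ a wall class $\beta_j=a_j+k_jg_j$, with $a_j\in L_i$, blocks $g_j$ at $y_{ij}$. By \eqref{eq:block} the $a_j$ are bounded modulo $\R g_j$, and so they are bounded, since $\hat g\notin L_\R$. Pass to a subsequence with $a_j=a$. Then $a\neq0$, so $a\cdot\hat g=a\cdot x\neq0$. If $k_j=0$, this contradicts blocking for large $j$. If $k_j\neq0$, then $\beta_j^2=a^2+2k_j\,a\cdot g_j$ is unbounded, which is also impossible. So $g=g_j$ is visible at $y_i'=y_{ij}$ for large $j$.

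For the last claim, the classes $\beta$ which block one of the given cusps somewhere in the box are finite in number modulo $L_i$, and do not lie in $L_i$. It suffices to take the $g_j$ outside the spans of $L_i$ and $\beta$.
\end{proof}

\subsection{Action near walls}

Fix a box $V_x\times V$ and a cusp $f$ which is visible somewhere in it. On each chamber $\mc C$ of the arrangement in $V\cap f^\perp$ we have a category $D_f(\mc C)$. We now identify these categories with each other.

For a face $\Sigma$ of the arrangement let $L_\Sigma\ni f$ be the sublattice of $M$ orthogonal to $\Sigma$. A \emph{bridge} over $\Sigma$ is a pair $(g,y)$, where $y\in\Sigma$, the cusp $g$ is visible at $y$, and $L_\Sigma\oplus\Z g$ is primitive. By Lemma \ref{lem:aux}, bridges exist over a dense subset of every face of codimension at most 2.

The hyperplane $g^\perp$ of a bridge is transverse to $\Sigma$, so near $y$ it meets each adjacent chamber $\mc C$ in a nonempty convex set. Both cusps are visible there, which gives an equivalence $\Phi^{\mc C}_{fg}:D_g(\sigma,y)\to D_f(\mc C)$. If $\Sigma$ is the facet between chambers $\mc C_+$ and $\mc C_-$, put
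\[J(g,y)=\Phi^{\mc C_-}_{fg}\big(\Phi^{\mc C_+}_{fg}\big)^{-1}:D_f(\mc C_+)\to D_f(\mc C_-).\]

\begin{prop}\label{prop:J}
The equivalence $J(g,y)$ depends only on the facet. The composite of these equivalences along any closed gallery of chambers is the identity.
\end{prop}
\begin{proof}
For fixed $g$ the equivalence is locally constant in $y$.

\emph{Step 1.} Let $(g,y)$ and $(g',y)$ be bridges with $L_\Sigma\oplus\Z g\oplus\Z g'$ primitive. Then $\spn{f,g,g'}^\perp$ meets both $\mc C_\pm$ near $y$. Theorem \ref{thm:kernels} gives $\Phi^{\mc C_\pm}_{fg'}=\Phi^{\mc C_\pm}_{fg}\Phi_{gg'}$, with the same $\Phi_{gg'}$ on both sides. So $J(g,y)=J(g',y)$.

\emph{Step 2.} We show that $J(g,y)$ does not depend on $y$. On the convex set $\Sigma\cap g^\perp$ the cusp $g$ is blocked along finitely many hyperplanes. At a very general point $y$ of one of them, $L=M\cap y^\perp$ has rank 4. Lemma \ref{lem:aux} gives a cusp $g'$ with $L\oplus\Z g'$ primitive which is visible at a nearby point $y'$ of the same hyperplane. Near $y'$ the set $\Sigma\cap g^\perp\cap g'^\perp$ has points on both sides of the hyperplane. By Step 1, $J(g,\cdot)$ equals $J(g',y')$ on both sides.

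\emph{Step 3.} Let $(g_1,y_1)$ and $(g_2,y_2)$ be bridges close to a given point of $\Sigma$. Apply Lemma \ref{lem:aux} with $L_i=L_\Sigma\oplus\Z g_i$. It gives a cusp $g$ which is visible together with $g_i$ at a point of $\Sigma$, for $i=1,2$. By Steps 1 and 2 both bridges give the same equivalence as $g$. Since $\Sigma$ is connected, this proves the first claim.

\emph{Step 4.} As $V\cap f^\perp$ is convex, it is enough to check the galleries around faces of codimension 2. Let $(g,y)$ be a bridge over such a face. Near $y$ the cusp $g$ gives bridges over all the adjacent facets. So each step of the gallery is $\Phi_{fg}^{\mc C'}(\Phi_{fg}^{\mc C})^{-1}$, and the product is the identity.
\end{proof}

We write $D_f(V)$ for the categories $D_f(\mc C)$ identified in this way. For a bridge $(g,y)$ over any face, all the $\Phi_{fg}^{\mc C}$ agree as functors to $D_f(V)$.

\subsection{Compatibility of cusps}

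Two cusps are \emph{linked} in a subset of $V$ if they form a primitive pair and are both visible at some point of that subset.

\begin{lem}\label{lem:link}
If $f$ and $g$ are linked in $V$, then $\Phi_{fg}:D_g(V)\to D_f(V)$ does not depend on the point at which both are visible.
\end{lem}
\begin{proof}
These points form the complement of finitely many hyperplanes in $V\cap\spn{f,g}^\perp$. At a very general point $y$ of one of them, $L=M\cap y^\perp$ has rank 3. Choose $h$ with $L\oplus\Z h$ primitive which is visible at a nearby $y'\in L^\perp$. Then $(h,y')$ is a bridge for the arrangements of both $f$ and $g$. So $\Phi_{fh}$ and $\Phi_{gh}$ are constant near $y'$ as functors to $D_f(V)$ and $D_g(V)$. The space $\spn{f,g,h}^\perp$ meets both sides of the hyperplane near $y'$, and there $\Phi_{fg}=\Phi_{fh}\Phi_{gh}^{-1}$.
\end{proof}

A \emph{chain} is a path in $\Per$ cut into finitely many pieces, each with a cusp visible along it, such that consecutive cusps are equal or form a primitive pair. The category $D_f$ is constant along each piece. The \emph{transport} of the chain is the composite of the equivalences $\Phi_{fg}$ at the junctions.

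\begin{prop}\label{prop:local}
Every neighborhood $O$ of a point of $\Per$ contains a neighborhood $O'$ of that point such that
\begin{enumerate}[(i)]
\item $O'$ contains marked points, and any two of them are joined by a chain in $O$,
\item every closed chain in $O'$ has trivial transport.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a box in $O$ around the point and a small $\epsilon$ with $V(c^2\epsilon)\subset V$. Put $O'=V_x\times V(\epsilon)$. Marked points exist by Lemma \ref{lem:aux} with $L=0$ and a smaller radius.

Let $f$ and $f'$ each be visible somewhere in $V(\epsilon)$. The same lemma gives a cusp $g$ linked with both in $V(c\epsilon)$. Any two marked points of the box with the same cusp are joined by a chain, since facets can be crossed by bridges. This proves (i).

Put $\theta_{ff'}=\Phi_{fg}\Phi_{gf'}:D_{f'}(V)\to D_f(V)$. Suppose that $g'$ is another choice of $g$. Apply Lemma \ref{lem:aux} to the four lattices $\spn{f,g}$, $\spn{f',g}$, $\spn{f,g'}$ and $\spn{f',g'}$. It gives a cusp $h$ which completes each pair to a primitive triple visible at a point of $V$. By Theorem \ref{thm:kernels} and Lemma \ref{lem:link},
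\[\Phi_{fg}\Phi_{gf'}=\Phi_{fh}\Phi_{hf'}=\Phi_{fg'}\Phi_{g'f'}.\]
So $\theta_{ff'}$ is well defined. Choosing one $g$ linked with three cusps shows that $\theta_{ff'}\theta_{f'f''}=\theta_{ff''}$. If $f$ and $f'$ are linked in $V(\epsilon)$, applying Lemma \ref{lem:aux} to $\spn{f,f'}$ shows that $\theta_{ff'}=\Phi_{ff'}$. So the transport of a closed chain in $O'$ is $\theta_{ff}$, which is the identity.
\end{proof}

\subsection{Main theorem}

Let $e$ and $f$ be the vectors of $\tilde H(X)$ used to define $\Lambda$. Take the base point $\Omega_0=\exp(i\omega_0)e$, where $\omega_0$ is ample and $\omega_0^2>C$. An element of $\pi_1^{orb}(\Per/G)$ is an element $\gamma\in G$ together with a homotopy class of paths from $\gamma\Omega_0$ to $\Omega_0$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:hyp}. Every homotopy class of paths between marked points of $\Per$ contains a chain, and the transport depends only on the homotopy class. The resulting local system is $G$-equivariant and defines a homomorphism
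\[\Theta:\pi_1^{orb}(\Per/G)\to\Aut D^b(X)\]
with the following properties.
\begin{enumerate}[(i)]
\item An element over $\gamma$ conjugates the action of $\xi\in\so(\Lambda_\Q)$ on $H^*(X)$ to that of $\gamma\xi\gamma^{-1}$.
\item For $\ell\in\NS(X)$, the element given by $\exp(\ell)$ and the path $\exp((1-s)\ell)\Omega_0$ acts by $-\otimes\mc L_\ell$.
\item Let $b,\omega\in\NS(X)_\R$, where $\omega$ lies in a chamber of the positive cone and $\omega^2>C$. Then $f$ is visible at $\exp(b+i\omega)e$, and the category there is $D^b(X')$ for the marked model $X'$ on which $\omega$ is ample.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{prop:local} and compactness, two things hold near any compact subset of $\Per$. Closed chains of small diameter have trivial transport. Marked points are dense, and sufficiently close ones are joined by chains of arbitrarily small diameter.

So every path between marked points is homotopic to a chain. Given a homotopy between two chains, subdivide it into a fine grid. Replace the interior vertices by nearby marked points and the edges by small chains. Each square is then a small closed chain, so the two transports agree.

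An element $\gamma\in G$ preserves wall classes, cusps, frames and orientations. Changing the marking by $\gamma$ identifies $D_g(\sigma,y)$ with $D_{\gamma g}(\sigma,\gamma y)$ for each cusp $g$. This identification takes kernels to kernels, so by uniqueness it commutes with transport. Define $\Theta$ as this identification followed by transport along the path. Since transport commutes with $\so(\Lambda_\Q)$, we get (i).

For (iii) write $\exp(b+i\omega)e=x+iy$, and let $\beta=\exp(b)(re+a+sf)$ be a wall class orthogonal to $y$. Then $a\cdot\omega=0$, so $a^2\le0$ and $2rs\ge\beta^2\ge-C$. The number $r=\beta\cdot f$ is an integer. If it is nonzero then
\begin{equation}\label{eq:large}
2(\beta\cdot f)(\beta\cdot x)=2rs+r^2\omega^2>0.
\end{equation}
The case $r=0$ does not occur, because $\omega$ lies in a chamber. So $f$ is visible, and the twist vanishes in the frame $e$. This also shows that the fiber at $\Omega_0$ is $D^b(X)$.

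In (ii) the cusp $f$ is visible along the whole path, by (iii). So only the change of frame from $\exp(\ell)e$ to $e$ remains, and this is the tensor product with $\mc L_\ell$.
\end{proof}

\paragraph{Flops}
By \eqref{eq:large}, the only hyperplanes which meet the region $\omega^2>C$ are
\begin{equation}\label{eq:periodic}
a\cdot(b+i\omega-\delta/2)=k,\qquad k\in\Z,
\end{equation}
where $a\in H_2(X,\Z)$ is an algebraic wall class.

\begin{cor}\label{cor:flops}
Assume \eqref{eq:hyp}. The fundamental groupoid of the complement of the hyperplanes \eqref{eq:periodic} in the region $\omega^2>C$ acts on the derived categories of the marked birational models of $X$, compatibly with tensoring by line bundles. If the ample cone of $X$ is not the whole positive cone, then $\Theta$ has infinite image on $\pi_1(\Per)$.
\end{cor}
\begin{proof}
The first statement is the restriction of Theorem \ref{thm:main}. Let $X'$ be the model across a facet of the ample cone, and let $F_b:D^b(X)\to D^b(X')$ be the transport across that facet at a general $b$. By equivariance $F_{b+\ell}=\mc L_\ell\otimes F_b(\mc L_\ell^{-1}\otimes-)$.

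Suppose that $F_{b+\ell}=F_b$ with $\ell$ ample on $X$. Then each $F_b^{-1}(\mc O_z)$ is fixed by tensoring with $\mc L_\ell$, and so has finite support. By Lemma \ref{lem:rigid} the two marked models coincide, which is false. So the autoequivalences $F_b^{-1}F_{b+k\ell}$ for $k\in\Z$ are pairwise distinct.
\end{proof}

\begin{eg}
Let $X=S^{[n]}$ and $\delta^\vee=\delta/(2n-2)$. The classes $k\delta^\vee$ for $1\le k\le n$ are wall classes. So are the classes $\alpha+k\delta^\vee$ for $|k|<n$ and $\alpha$ a $-2$ class of $S$. When $\alpha$ runs over the roots of a contractible collection of curves, their hyperplanes in the positive cone are the affine root hyperplanes which appear at a corner of the nef cone in \cite[\S 6]{DeH}. Corollary \ref{cor:flops} gives derived equivalences across these walls, and one system of relations which holds at all corners at once.
\end{eg}

\paragraph{Other Picard numbers}
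Let $\mc X\to T$ be a smooth projective family of varieties of $\Kn$ type over a smooth connected variety. Let $N\subset H^2$ be a constant primitive lattice of divisor classes containing a relatively ample class. The family is \emph{complete} if its periods contain an open subset of the period domain of $N^\perp$. Define $\Per(N)$ using $M_N=\Lambda^*\cap(\Q e\oplus N_\Q\oplus\Q f)$ in place of $M$. Define $G_N$ as $G$, with Hodge isometries replaced by isometries acting by $\pm1$ on $N^\perp\subset H^2$.

\begin{thm}\label{thm:general}
Let $\mc X\to T$ be complete. For all $t$ in a dense Zariski open subset of $T$ there is a homomorphism $\pi_1^{orb}(\Per(N)/G_N)\to\Aut D^b(X_t)$ with properties (i) and (ii) of Theorem \ref{thm:main}.
\end{thm}
\begin{proof}
We first find a suitable fiber of Picard number at least 8. Choose a period in the open set. Choose a negative definite real subspace of $N^\perp_\R$ orthogonal to it, of dimension $\max(8-\rk N,0)$, which contains no nonzero rational vector. A sufficiently close rational subspace $K$ contains no nonzero vector of square at least $-C$ of the projection of $\Lambda^*$ to $N^\perp_\Q$. Let $X_0$ be a fiber whose period is nearby and very general in $K^\perp$.

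A wall class of $X_0$ outside $M_N$ has a component in $K$ of square less than $-C$. So its component in $M_N\otimes\Q$ has positive square, and is orthogonal to no positive plane of $M_N\otimes\R$. Thus $\Per(N)$ lies in the domain $\Per$ of $X_0$, and $G_N\subset G$. Theorem \ref{thm:main} gives the action on $D^b(X_0)$.

Let $\mc K$ be the Fourier--Mukai kernel of an element of the image. By (i) its Chern character is invariant under the diagonal action of $\so(N^\perp)$, and so it remains Hodge on $\mc X\times_T\mc X$. Since $\mc K$ defines an equivalence, $\Ext^1(\mc K,\mc K)=HH^1(X_0)=0$, and the polyvector fields on the first factor give an isomorphism $HT^2(X_0)\to\Ext^2(\mc K,\mc K)$.

The composite of this isomorphism with the semiregularity map is contraction with $\ch(\mc K)$ \cite{BF,Hua}. That map is injective, because $\ch(\mc K)$ is a nondegenerate tensor and $HT^2(X_0)$ acts faithfully on the holomorphic volume form. So $\mc K$ is semiregular. A semiregular complex whose Chern character remains Hodge is unobstructed \cite{Pri}. Since the moduli stack of complexes is algebraic \cite{Lie}, $\mc K$ extends over an \'etale neighborhood of the point of $T$. The extension is unique near that point, because $\Ext^1(\mc K,\mc K)=0$.

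The group $G_N$ acts on $M_N$ through an arithmetic group, with finite kernel and finitely many orbits of wall classes. So a finite cover of $\Per(N)/G_N$ is homotopy equivalent to a circle bundle over a quasi-projective variety, and $\pi_1^{orb}(\Per(N)/G_N)$ is finitely presented. Extend the kernels of finitely many generators and their inverses over one connected \'etale neighborhood, including the loops (ii) for a basis of $N$ among the generators. By uniqueness, the finitely many relations and property (ii) hold after shrinking it. Property (i) is preserved by parallel transport. The image of the neighborhood in $T$ is the required open set.
\end{proof}

\paragraph{Further questions}
The bound on the Picard number enters only through the supply of auxiliary cusps, and we expect Theorem \ref{thm:main} to hold without it. It is natural to hope that the local system comes from a covering of $\Per$ by a submanifold of the space of stability conditions, as it does for $n=1$. We do not claim that $\Theta$ is injective, or that the monodromy is nontrivial around every hyperplane. The hyperplane corresponding to the orbifold $[S^n/\mathfrak S_n]$, for instance, should be removable.

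It would also be interesting to compare the equivalences of Proposition \ref{prop:J} with the window equivalences of \cite{HL,HLS}. At a corner of the nef cone of $S^{[n]}$ they should be categorical lifts of the quantum Weyl group operators of the local quiver variety. Such a comparison would show which part of the quantum version of the action of \cite{DeH} survives on a compact surface.

\end{document}
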